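\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\aA}{{\cal A}}
\newcommand{\CC}{{\cal C}}
\newcommand{\EE}{{\cal E}}
\newcommand{\II}{{\cal I}}
\newcommand{\OO}{{\cal O}}
\newcommand{\RR}{{\cal R}}
\newcommand{\dv}{\mathop{\rm div}}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Prescribed blow-up sets for the defocusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We study the set where a smooth solution of the defocusing Schr\"odinger equation in $\R^d$, $d\ge4$, becomes singular. For all large odd powers, we prove that any non-empty compact subset of a smooth submanifold of codimension three is a blow-up set. No symmetry is required. The singularity is produced by the collapse of a thin empty tube in the associated compressible fluid.}\\

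{\small\textbf{R\'esum\'e.} Pour toute puissance impaire assez grande, nous montrons que tout compact non vide d'une sous-vari\'et\'e lisse de codimension trois de $\R^d$, $d\ge4$, est l'ensemble d'explosion d'une solution r\'eguli\`ere de l'\'equation de Schr\"odinger d\'efocalisante. La singularit\'e provient de l'effondrement d'un tube vide dans le fluide compressible associ\'e.}\\

Keywords: defocusing Schr\"odinger equation, blow-up set, collapsing cavity, boundary layer
\tableofcontents

\section{Introduction}

We consider the equation
\begin{equation}\label{nls}
i\p_tu+\Delta u=|u|^{p-1}u
\end{equation}
in $\R^d$, where $p$ is an odd integer. The \emph{blow-up set} of a smooth solution defined for $t\in[-T,0)$ consists of the points having no neighbourhood in which $u$ stays bounded as $t\to0$. We prove that, for large $p$, this set can be any non-empty compact subset of a smooth submanifold of codimension three. In $\R^4$, for example, it can be a segment, any smooth simple closed curve, or a Cantor set.

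We first review what is known. Bourgain \cite{Bo} conjectured that smooth solutions of (\ref{nls}) are global even when the equation is energy-supercritical. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} disproved this for four pairs $(d,p)$ with $d\ge5$. Non-radial examples are given in \cite{CGSS}, and a stable one on the twelve-dimensional torus in \cite{OA}. Recently, Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} reached dimensions three and four. In these works the singularity forms at a point. Adding variables turns a point into a flat subspace, but the solution then has infinite energy in $\R^d$.

For focusing equations, Merle \cite{Me} prescribed any finite blow-up set. Blow-up on a round sphere or circle is obtained, under rotational symmetry, in \cite{Ra,RS,HR,Zw}. Arbitrary compact sets were realized by Cazenave, Martel and Zhao for focusing wave equations \cite{CMZ2} and for a Schr\"odinger equation with a dissipative-type source term \cite{CMZ1}. There the singularity is driven by an ordinary differential equation, which cannot happen for (\ref{nls}), since $i\dot u=|u|^{p-1}u$ preserves $|u|$. For the power Schr\"odinger equation in $\R^d$, of either sign, we know of no earlier finite energy example whose blow-up set is infinite and is not a round sphere.

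As in \cite{MRRS}, we use a self-similar solution of the compressible Euler equations which concentrates fast enough for the quantum pressure to be negligible. Our profile is a collapsing empty cavity in $\R^3$. Such flows go back to Rayleigh \cite{Ray}, Hunter \cite{Hu} and Lazarus \cite{La}; see \cite{JT,Ki} for rigorous work on self-similar flows with vacuum. We construct the one we need in the Appendix. We place a cavity in each normal space of the submanifold and delay its collapse outside the given set; the use of such a delay comes from \cite{CMZ1,CMZ2}. The quantum pressure is not negligible at the edge of the cavity. It creates a Painlev\'e-type layer, familiar from the Thomas--Fermi limit \cite{KS}, which we match to all orders with the flow, in the spirit of \cite{Gr}. We then solve (\ref{nls}) backward from the singular time, as in \cite{Me}. The scheme of an all-order expansion followed by a backward energy estimate, and the treatment of resonant exponents by a meromorphic family of ordinary differential equations, follow the work of Shao, Wei and Zhang \cite{SWZ} on the wave equation.

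\medskip\noindent\textbf{Notation.} We set $\al=p-1$ and $\nu=2/\al$, so that $1/\nu$ is an integer. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. An estimate containing $\e$ holds for every $\e>0$. We put $H^\infty=\bigcap_kH^k(\R^d)$ and $a_+=\max(a,0)$.

\section{Blow-up on a given set}

\subsection{Main result}

\begin{theorem}\label{main}
There is $p_0$ such that for any odd $p\ge p_0$ there is $r\in(2,11/4)$ with the following property. Let $d\ge4$, let $M\subset\R^d$ be a smooth embedded submanifold of dimension $d-3$, and let $K\subset M$ be compact and non-empty. Then (\ref{nls}) has a solution $u\in C([-T,0),H^\infty)$, for some $T>0$, whose blow-up set is $K$. Moreover, $u$ extends smoothly to $t=0$ outside $K$, and
$$\|u(t)\|_{L^\infty}^{p-1}\asymp|t|^{2/r-2}\quad\text{as }t\to0 .$$
\end{theorem}

In particular, every number in $[0,d-3]$ is the Hausdorff dimension of a blow-up set.

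\begin{remark}
Codimension three is optimal for submanifolds along which the singularity is at least scale-critical. Indeed, suppose that $|u(0,\cdot)|\gtrsim\mathop{\rm dist}(\cdot,M')^{-2/\al}$ near a piece of a submanifold $M'$ of codimension one or two. Then $\int|u(0,\cdot)|^{p+1}=\infty$, which contradicts conservation of energy and the Fatou lemma. We do not decide whether dimensions between $d-3$ and $d-2$ occur. The number $p_0$ is not explicit, and we make no claim of stability.
\end{remark}

\subsection{Proof of Theorem \ref{main}}\label{S:proof}

The numbers $r$ and $y_*>1$ are given by Proposition \ref{profile} below. A point near $M$ is written as $q+x$, where $q\in M$ and $x$ is normal to $M$ at $q$. Let $R=|x|$ and $\omega=x/R$. Take a smooth function $f_0\ge0$ on $M$ whose zero set is $K$ and which equals $1$ outside a compact set. All derivatives of $f=e^{-1/f_0}$ are $O(f^{1-\e})$. For $t\le0$, define
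$$\tau=f(q)-t,\qquad y=R\tau^{-1/r},\qquad \ell=\tau\, n(y),$$
where $n$ is smooth and positive, $n(y)=1$ for $y\le2y_*$, and $n(y)=y^r$ for large $y$. Thus $\ell\asymp|t|+f(q)+R^r$. We use this definition where $\ell\le\ell_0$, with $\ell_0$ small. We extend $\ell$ smoothly to
$$\Omega=([-1,0]\times\R^d)\setminus(\{0\}\times K),$$
so that it is at least $\ell_0$ elsewhere and is constant outside a compact set. Then
\begin{equation}\label{ell}
|t|\lesssim\ell,\qquad|\nabla^k\ell|+\ell\,|\p_t\nabla^k\ell|\lesssim\ell^{1-k/r},\quad k\le3 .
\end{equation}
A smooth function is \emph{moderate} if each of its derivatives is $O(\ell^{-N})$ for some $N$, and \emph{flat} if each of them is $O(\ell^N)$ for every $N$. The next two propositions are proved in Sections \ref{S:app} and \ref{S:lin}, respectively.

\begin{proposition}\label{approx}
There are real moderate functions $A\ge0$ and $S$ on $\Omega$, vanishing outside a compact set, with the following properties. Put $v=2\nabla S$, $D_t=\p_t+v\cdot\nabla$ and $P=\p_tS+|\nabla S|^2+A^\al$.
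\begin{enumerate}
\item[(i)] The functions $\Delta A-PA$ and $D_tA+\frac12A\dv v$ are flat.
\item[(ii)] We have $|v|\lesssim\ell^{1/r-1}$, $|\nabla v|\lesssim\ell^{-1}$ and $A^\al\lesssim\ell^{2/r-2}$. Moreover, $A^\al\gtrsim\ell^{2/r-2}$ if $y\ge2$ and $\ell$ is small.
\item[(iii)] $\Omega=\Omega_1\cup\Omega_2$, where $A\gtrsim\ell^{C_0}$ on $\Omega_1$ for some $C_0$. On $\Omega_2$, with $P^\sharp=P_++\ell^{-2/r}$,
$$|P|+\ell|D_tP|+\ell^2|\nabla\dv v|^2\lesssim P^\sharp,\qquad|\nabla A|^2\lesssim P^\sharp A^2+O(\ell^\infty).$$
\end{enumerate}
\end{proposition}

\begin{proposition}\label{linear}
Let $U=Ae^{iS}+W$, where $W$ is flat and compactly supported. For any $k\ge1$ there is $N_k$ with the following property. Let $N\ge N_k$ and $-1\le t_0<t_1<0$, and let $w\in C([t_0,t_1],H^\infty)$ satisfy
\begin{equation}\label{lin}
i\p_tw+\Delta w=\big(1+\tfrac\al2\big)|U|^\al w+\tfrac\al2|U|^{\al-2}U^2\bar w+F,\qquad w(t_1)=0,
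\end{equation}
with $\|F(t)\|_{H^k}\le|t|^N$. Then $\|w(t)\|_{H^k}\le C|t|^{N-N_k}$, where $C$ does not depend on $t_0,t_1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} By Proposition \ref{approx}(i), $Ae^{iS}$ solves (\ref{nls}) up to a flat error. We look for $W\sim\sum_{j\ge1}t^jW_j$ such that the error
$$e=i\p_tU+\Delta U-|U|^\al U,\qquad U=Ae^{iS}+W,$$
has zero Taylor series at $t=0$ outside $K$. This determines the $W_j$ recursively. Each of them is a finite sum of products of moderate factors, at least one of which is flat. Borel summation gives a flat compactly supported $W$ with this Taylor series. The error $e$ is flat, so all its derivatives are bounded. By the Taylor formula, $\|e(t)\|_{H^k}\lesssim|t|^N$ for all $k,N$.

\textbf{Step 2.} Let $t_n\uparrow0$, and let $u_n=U+w_n$ be the solution of (\ref{nls}) with $w_n(t_n)=0$. Fix $k>d/2$. As long as $\|w_n\|_{H^k}\le1$, the function $w_n$ solves (\ref{lin}) with
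$$\|F\|_{H^k}\lesssim\|e\|_{H^k}+|t|^{-C_k}\|w_n\|_{H^k}^2 .$$
Let $N\ge N_k+C_k+1$. If $\|w_n\|_{H^k}\le|t|^N$ on an interval ending at $t_n$, Proposition \ref{linear} improves this bound to $C|t|^{N+1}$. Hence there is $T>0$, independent of $n$, such that $u_n$ exists on $[-T,t_n]$ and $\|w_n\|_{H^k}\le|t|^N$ there.

For larger $k$ and $N$, the same argument applies on a shorter interval $[-T',t_n]$, and persistence of regularity applies on $[-T,-T']$. Thus $\|w_n\|_{H^k}\le C_{k,N}|t|^N$ on $[-T,t_n]$ for all $k,N$. A subsequence converges in $C^\infty_{\rm loc}$ to a solution $u=U+w$, and $w$ obeys the same bounds. The function $U$ is smooth on $\Omega$. For $q\in K$ and $R=2|t|^{1/r}$ we have $y=2$ and $\ell\asymp|t|$. The theorem now follows from Proposition \ref{approx}(ii).
\end{proof}

\section{Linearized equation}\label{S:lin}

This section contains the proof of Proposition \ref{linear}. The function $\phi=e^{-iS}w$ satisfies
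\begin{equation}\label{phi}
i\big(D_t+\tfrac12\dv v\big)\phi=-\Delta\phi+P\phi+\al A^\al\Re\phi+\Xi\phi+e^{-iS}F,
\end{equation}
where $\Xi\phi=\Xi_1\phi+\Xi_2\bar\phi$ with flat $\Xi_1,\Xi_2$. Define
$$Q(\phi)=\int|\nabla\phi|^2+P|\phi|^2+\al A^\al(\Re\phi)^2,\qquad\EE(\phi)=Q(\phi)+C_1|t|^{-2/r}\|\phi\|_{L^2}^2 .$$

\textbf{Step 1.} We use a ground state representation of $Q$. For a large integer $N_0$, set
$$a=\ell^{N_0},\qquad b=A+a,\qquad\theta=a/b,\qquad\Pi=\theta P_++|t|^{-2/r}.$$
By Proposition \ref{approx}(i), the following identities hold up to flat functions:
$$P_1:=P-\frac{\Delta b}b=\theta P-\theta\frac{\Delta a}a,\qquad\gamma:=\frac{D_tb}b+\frac{\dv v}2=\theta\Big(\frac{D_ta}a+\frac{\dv v}2\Big).$$
From (\ref{ell}) and Proposition \ref{approx}(ii) we get
$$|D_t\theta|\lesssim\theta/\ell,\qquad|\nabla\theta|\lesssim\theta\big(\ell^{-1/r}+|\nabla A|/b\big).$$
It follows that
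\begin{equation}\label{pt}
|P_1-\theta P_+|\lesssim|t|^{-2/r},\qquad|D_tP_1|\lesssim\Pi/|t|,\qquad|\nabla\gamma|^2\lesssim\Pi/t^2 .
\end{equation}
Indeed, on $\Omega_2$ this follows from Proposition \ref{approx}(iii). On $\Omega_1$ we have $\theta\lesssim\ell^{N_0-C_0}$, and we choose $N_0$ so large that $\theta$ times each of $P$, $D_tP$, $\nabla\dv v$ and $\nabla A/A$ is bounded.

With $\psi=\phi/b$, integration by parts gives
\begin{equation}\label{gs}
Q(\phi)=\int b^2|\nabla\psi|^2+P_1|\phi|^2+\al A^\al(\Re\phi)^2 .
\end{equation}
Hence, for large $C_1$,
$$\EE(\phi)\asymp\int b^2|\nabla\psi|^2+\Pi|\phi|^2+A^\al(\Re\phi)^2 .$$
Since $|\nabla\phi|\le b|\nabla\psi|+C\ell^{-C}|\phi|$, we also have
\begin{equation}\label{equiv}
|t|^C\|w\|_{H^1}^2\lesssim\EE(\phi)\lesssim|t|^{-C}\|w\|_{H^1}^2,\qquad\EE(i\Xi\phi)\lesssim\EE(\phi).
\end{equation}

\textbf{Step 2.} Let us differentiate $\EE$, omitting at first the last two terms of (\ref{phi}). The other terms on the right-hand side form the gradient of $Q/2$, so they do not contribute to $dQ/dt$. We may thus compute $dQ/dt$ as if $(D_t+\frac12\dv v)\phi=0$. In that case $D_t\psi=-\gamma\psi$, while $\p_tb^2+\dv(b^2v)=2\gamma b^2$. Using (\ref{gs}), we obtain
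\begin{align*}
\frac{dQ}{dt}={}&-2\Re\int b^2\Big(\sum_{j,k}\p_jv_k\,\p_j\bar\psi\,\p_k\psi+\psi\nabla\bar\psi\cdot\nabla\gamma\Big)\\
&+\int D_tP_1|\phi|^2+\al D_t(A^\al)(\Re\phi)^2 .
\end{align*}
Here $D_tA^\al=-\frac\al2A^\al\dv v$ up to a flat function. By (\ref{pt}), $|dQ/dt|\lesssim\EE/|t|$. Furthermore, $A^{\al/2}\lesssim|t|^{1/r-1}$ gives
$$|t|^{-2/r}\Big|\frac d{dt}\|\phi\|_{L^2}^2\Big|\le2\al|t|^{-2/r}\int A^\al|\Re\phi||\phi|\lesssim\EE/|t| .$$
Restoring the two omitted terms and using (\ref{equiv}), we find
$$\Big|\frac d{dt}\EE^{1/2}\Big|\le\frac C{|t|}\EE^{1/2}+C|t|^{-C}\|F\|_{H^1}.$$
The Gronwall inequality proves the proposition for $k=1$. A derivative of $w$ of order $k-1$ solves (\ref{lin}) with a source bounded in $H^1$ by $\|F\|_{H^k}+C|t|^{-C}\|w\|_{H^{k-1}}$. The general case follows by induction. \qed

\section{Approximate solution}\label{S:app}

\subsection{Model problems}

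For $u=e^{G+iS}$, equation (\ref{nls}) is equivalent to $E_1=E_2=0$, where
\begin{align*}
E_1&=\ell^{2-2/r}\big(\p_tS+|\nabla S|^2+e^{\al G}-\Delta G-|\nabla G|^2\big),\\
E_2&=\ell\,\big(\p_tG+2\nabla S\cdot\nabla G+\Delta S\big).
\end{align*}
We call $(E_1,E_2)$ the \emph{residual}. Keeping only derivatives in $t$ and $x$ and dropping the quantum pressure $\Delta G+|\nabla G|^2$, we get the Euler equations in $\R^3$. The following result is proved in the Appendix.

\begin{proposition}\label{profile}
For small $\nu>0$ there are $r\in(2,11/4)$ and analytic functions $\Psi,H$ on $[1,\infty)$ such that
$$S_0=\tau^{2/r-1}\Psi(y),\qquad e^{\al G_0}=h_0=\tau^{2/r-2}H(y)$$
solve the Euler equations for $y>1$. With $V=y/r+2\Psi'$, we have:
\begin{enumerate}
\item[(i)] $V(1)=H(1)=0$, $H'(1)=\kappa:=\frac{r-1}{2r^2}$, and $H>0$ on $(1,\infty)$;
\item[(ii)] $\al H-V^2$ has exactly one zero $y_*$ in $(1,\infty)$, this zero is simple, and $V(y_*)>0$;
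\item[(iii)] $y^{r-2}\Psi$ and $y^{2r-2}H$ are smooth functions of $y^{-r}$ up to $0$, and the second one is positive there.
\end{enumerate}
\end{proposition}

Set $z=y-1$ and
$$\eta=\frac{2(r-2)}{3r},\qquad\de=\kappa^{-1/3}\ell^\eta,\qquad Y=\frac z\de,\qquad L=|\log\de| .$$
The number $\de$ is the relative width of the layer. It tends to zero with $\ell$ because $r>2$.

We need two families of functions, indexed by $a\in\nu\mathbb Z$. In both, expansions may be differentiated term by term and contain finitely many $j$ for each $k\ge0$.
\begin{itemize}
\item $\OO_a$ consists of the smooth functions of $y\in(1,\infty]$, with $y^{-r}$ as coordinate at $\infty$, which are analytic near $y_*$ and have an expansion in $z^{a+\nu k}(\log z)^j$ as $z\to0$.
\item $\II_a$ consists of the smooth functions of $Y\in\R$ whose derivatives of all orders $\ge0$ are polynomially bounded, and which have an expansion in $Y^{a-\nu k}(\log Y)^j$ as $Y\to+\infty$.
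\end{itemize}
Let $\CC$ be the algebra of finite sums of functions $c(q,\omega)\ell^a(\log\ell)^j$, $a\in\R$, where $c$ is smooth and polynomial in $\omega$. If $a<0$, we require all derivatives of $c$ to be $O(f^{-a-\e})$. As $f\lesssim\ell$, elements of $\CC$ are $O(\ell^{-\e})$. Note that
\begin{equation}\label{small}
\ell^{-1}\p_qf\in\CC,\qquad\ell^{1/r}\in\de^2\CC,
\end{equation}
the second relation being a consequence of $r<11/4$.

The next two lemmas are proved in Sections \ref{S:outer} and \ref{S:layer}, respectively.

\begin{lemma}\label{outer}
Let $\mu\in\R$, $f_1\in\de^\mu\CC\otimes\OO_0$ and $f_2\in\de^\mu\CC\otimes\OO_{-1}$. Put $D_0=\p_t+2\nabla_xS_0\cdot\nabla_x$. There are $\varphi\in\de^\mu\CC\otimes(\R+\OO_1)$ and $g\in\de^\mu\CC\otimes\OO_{-1}$ such that $\Phi=\ell^{2/r-1}\varphi$ and $g$ solve the linearized Euler equations
$$D_0\Phi+\al h_0g=\ell^{2/r-2}f_1,\qquad D_0g+h_0^{-\nu}\mathop{\rm div}\nolimits_x(h_0^\nu\nabla_x\Phi)=\ell^{-1}f_2 .$$
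\end{lemma}

\begin{lemma}\label{layer}
The equation $B''=B^{\al+1}-YB$ has a positive solution on $\R$ with the following properties.
\begin{enumerate}
\item[(i)] $B\sim Y^{1/\al}(1+\sum_{k\ge1}b_kY^{-3k})$ at $+\infty$, $B'/B\asymp|Y|^{1/2}$ for $Y\le-1$, and $\log B\in\II_0$.
\item[(ii)] For any $J\in\II_a$ there is $J_1\in\II_{a-1}$ with $\al B^\al J_1-B^{-2}(B^2J_1')'=J$.
\item[(iii)] If $J\in\II_{-1-\nu}$, then $B^{-2}\int_{-\infty}^YB^2J\in\II_{-\nu}$.
\end{enumerate}
\end{lemma}

\subsection{Two-scale expansions}

We work in the region $Y\ge-4L$, $\ell\le\ell_0$. Fix cut-off functions $\chi_+(Y)$, equal to $0$ for $Y\le1$ and to $1$ for $Y\ge2$, and $\chi_-(z)$, equal to $1$ near $z\le0$ and supported in $z<y_*-1$. For $\mu,\la\in\nu\mathbb Z$, the \emph{outer} and \emph{inner terms of order} $(\mu,\la)$ are
$$c\,\de^\mu F(y)\chi_+(Y),\quad F\in\OO_{\la-\mu},\qquad\text{and}\qquad c\,\de^\la J(Y)\chi_-(z),\quad J\in\II_{\la-\mu},$$
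where $c\in\CC$. Up to factors $\de^{-\e}$, both have size $\de^\mu z^{\la-\mu}$ for $\de\le z\le1$.

Let $\aA^{\mu,\la}$ be the space of functions with an asymptotic expansion $\sum_{k\ge0}T_k$, where $T_k$ is a finite sum of terms of order $(\mu+k\nu,\la+k\nu)$. This means that each derivative of the $N$-th remainder is $O(\de^{N\nu-C})$, with $C$ independent of $N$. Elements of $\aA^{\mu,\la}$ are $O(\de^{\min(\mu,\la)-\e})$. We write $\p_s=-\tau\p_\tau-\frac Rr\p_R$; this is the derivative in $s=-\log\tau$ at fixed $y,\omega,q$.

\begin{lemma}\label{calc}
\begin{enumerate}
\item[(i)] The spaces $\aA^{\mu,\la}$ decrease in each index, and orders add under multiplication. If $g\in\aA^{\mu,\la}$ and $\mu,\la>0$, then $e^g-1\in\aA^{\mu,\la}$.
\item[(ii)] An element of $\aA^{\mu,\la}$ is a finite sum of outer terms of order $(\mu,\la)$ modulo $\aA^{\mu+\nu,\la}$. It is also a finite sum of inner terms of order $(\mu,\la)$ modulo $\aA^{\mu,\la+\nu}$.
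\item[(iii)] The derivative $\p_s$ and the derivatives in $(q,\omega)$ at fixed $\tau,R$ preserve $\aA^{\mu,\la}$. The operators $\ell\p_\tau$ and $\ell^{1/r}\nabla_x$ map it to $\aA^{\mu,\la-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $z=\de Y$ and $\log\de\in\CC$, a monomial $\de^\mu z^{\la-\mu}(\log z)^j\chi_+\chi_-$ is a sum of outer terms and also a sum of inner terms. Splitting off the leading monomials of $F$ or $J$ gives (ii) and the monotonicity. In a product $F(y)J(Y)\chi_+\chi_-$, split off the leading monomials of both factors. This yields inner and outer terms, plus $z^\nu Y^{-\nu}=\de^\nu$ times a product of the same type, and we iterate. Derivatives and products of cut-off functions create factors compactly supported in $Y$ or in $z>0$; in that case we expand the other factor. The remaining assertions follow by differentiation and by the Taylor formula.
\end{proof}

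We now account for the geometry of $M$. Let $X_j$ be horizontal lifts, for the normal connection, of a local frame of $M$. They are orthogonal to the normal spaces and preserve $R$. Hence
$$|\nabla F|^2=|\nabla_xF|^2+\sum a_{jk}X_jF\,X_kF,\qquad\Delta=\Delta_x+\sum a_{jk}X_jX_k+\sum a_jX_j+\beta\cdot\nabla_x,$$
with smooth coefficients, which belong to $\aA^{0,0}$ by the Taylor formula in $x$. At fixed $t$, the field $X_j$ is a derivative in $(q,\omega)$ plus $(X_jf)\p_\tau$. By (\ref{small}) and Lemma \ref{calc},
\begin{equation}\label{tang}
\ell^{1/r}X_j,\ \ \ell^{2/r}\nabla_x:\ \aA^{\mu,\la}\to\aA^{\mu+2,\la+1}.
\end{equation}
Denote by $(\RR_1,\RR_2)$ the part of the residual that contains $a_{jk}$, $a_j$ or $\beta$. If $\ell^{1-2/r}S$ and $G$ belong to $\aA^{0,0}$, then $\RR_1\in\aA^{2,2}$ and $\RR_2\in\aA^{2,1}$.

For $y\le2y_*$, write
$$S=\tau^{2/r-1}\Big(\Psi(1)-\frac{y^2-1}{4r}+\Sigma\Big),\qquad G=\frac{2/r-2}\al\log\tau+\Gamma .$$
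Let $\nabla_y$ and $\Delta_y$ refer to the variable $y\omega\in\R^3$, and set $c_0=\frac{2-2/r}\al-\frac3{2r}$. A direct computation gives
\begin{equation}\label{E}
\begin{aligned}
E_1={}&\p_s\Sigma+\big(1-\tfrac2r\big)\Sigma+|\nabla_y\Sigma|^2+\tfrac\kappa2(1-y^2)+e^{\al\Gamma}\\
&-\kappa\de^3\big(\Delta_y\Gamma+|\nabla_y\Gamma|^2\big)+\RR_1,\\
E_2={}&\p_s\Gamma+c_0+2\nabla_y\Sigma\cdot\nabla_y\Gamma+\Delta_y\Sigma+\RR_2 .
\end{aligned}
\end{equation}
For larger $y$ only the first index of $\aA^{\mu,\la}$ matters, and the quantum pressure again carries the factor $\de^3$.

\subsection{Solution to all orders}

A \emph{correction of order} $(\mu,\la)$ is a pair $(\varphi,g)$ with
$$\varphi,\ \ell^{1/r}\p_R\varphi\in\aA^{\mu,\la+1},\qquad g\in\aA^{\mu,\la}.$$
It replaces $(S,G)$ by $(S+\ell^{2/r-1}\varphi,G+g)$. We say that a residual has order $(\mu,\la)$ if $E_1\in\aA^{\mu,\la+1}$ and $E_2\in\aA^{\mu,\la}$.

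\textbf{Step 1. First approximation.} For the Euler profile we have $\Sigma=z^2k(y)$ and $e^{\al\Gamma}=H=\kappa z\,m(y)$, with $k,m$ analytic near $1$ and $m(1)=1$. The second Euler equation at $y=1$ gives $k(1)=-c_0/(2+2\nu)$. Define $\sigma$ by $\sigma(0)=0$ and
\begin{equation}\label{sigma}
\sigma'=-\frac\eta2Y-\Big(c_0-\frac{\eta(1+\nu)}2\Big)I(Y),\qquad I=B^{-2}\int_{-\infty}^YB^2 .
\end{equation}
Since $I-Y/(1+\nu)\in\II_{-\nu}$, we have $\sigma-k(1)Y^2\in\II_{1-\nu}$. Let $(S^1,G^1)$ coincide with $(S_0,G_0)$ outside the support of $\chi_-$, and be given on it by
$$\Sigma^1=z^2k(y)+\chi_-\de^2\big(\sigma(Y)-k(1)Y^2\big),\qquad\Gamma^1=\tfrac1\al\log H+\chi_-\log\big(Y^{-1/\al}B(Y)\big).$$
Where $\chi_-=1$, we have $\Gamma^1=\frac1\al\log(\kappa\de m)+\log B$, which makes sense for $z\le0$ as well. Thus $\Sigma^1\in\aA^{0,2}$, $\Gamma^1\in\aA^{0,0}$ and $e^{\al\Gamma^1}\in\aA^{0,1}$ on this region.

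For $Y\ge2$, the functions $\Sigma^1$ and $\Gamma^1$ differ from those of the Euler profile by elements of $\aA^{1+\nu,2}$ and $\aA^{3,0}$. So the residual has order $(1+\nu,0)$. As $\p_sY=\eta Y$, its leading inner terms are
$$\kappa\de\Big(B^\al-Y-\frac{B''}B\Big)\qquad\text{and}\qquad c_0-\frac{\eta\nu}2+(\eta Y+2\sigma')\frac{B'}B+\sigma'' .$$
Both vanish. Hence the residual has order $(1+\nu,\nu)$.

Call a pair \emph{admissible} if it is obtained from $(S^1,G^1)$ by a correction of order $(1+\nu,\nu)$. Let $\mu\ge1+\nu$ and $\la\ge\nu$. By (\ref{tang}), (\ref{E}) and Lemma \ref{calc}, a correction of order $(\mu,\la)$ changes the residual of an admissible pair by a quantity of order $(\mu,\la)$. Modulo order $(\mu+\nu,\la+\nu)$, this change is given by the linearization at $(S^1,G^1)$, without the terms $\RR_1,\RR_2$. We use this in two alternating steps.

\textbf{Step 2. Outer correction.} Suppose that the residual has order $(\mu,\la)$ with $\mu=\la+1$. By Lemma \ref{calc}(ii), it equals $-(f_1,f_2)\chi_+$ modulo order $(\mu+\nu,\la)$, where $f_1,f_2$ are as in Lemma \ref{outer}. Let $(\varphi,g)$ be given by that lemma. Write $\varphi=\varphi_0+\varphi_1$ with $\varphi_0\in\de^\mu\CC$ and $\varphi_1\in\de^\mu\CC\otimes\OO_1$. Then
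$$(\varphi_0+\chi_+\varphi_1,\ \chi_+g)$$
is a correction of order $(\mu,\la)$. The cut-off, the quantum pressure and the replacement of $(S^1,G^1)$ by $(S_0,G_0)$ produce only errors of order $(\mu+\nu,\la)$. So the new residual has order $(\mu+\nu,\la)$.

\textbf{Step 3. Inner correction.} Suppose that the residual has order $(\mu,\la)$ with $\mu=\la+1+\nu$. We take
$$g\in\de^\la\chi_-\,\CC\otimes\II_{-1-\nu},\qquad\varphi\in\de^{\la+2}\chi_-\,\CC\otimes\II_{1-\nu},$$
which is a correction of order $(\mu,\la)$. Modulo order $(\mu,\la+\nu)$, the changes in $E_1$ and $E_2$ are
$$\kappa\de\big(\al B^\al g-B^{-2}\p_Y(B^2\p_Yg)\big),\qquad\p_sg+2\sigma'\p_Yg+\de^{-2}B^{-2}\p_Y(B^2\p_Y\varphi).$$
The leading inner terms of $E_1$ have profiles in $\II_{-\nu}$. We cancel them by choosing $g$ with Lemma \ref{layer}(ii). The leading inner terms of $E_2$, and those of $\p_sg+2\sigma'\p_Yg$, have profiles in $\II_{-1-\nu}$. We cancel them by choosing $\varphi$ with Lemma \ref{layer}(iii). The new residual has order $(\mu,\la+\nu)$, and Step 2 applies again.

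\textbf{Step 4. Summation.} Each pair of steps raises both indices by $\nu$. We multiply the $j$-th correction by $1-\chi_+(\de/\de_j)$, where $\de_j\to0$ fast enough, and add them up. This Borel summation gives an admissible pair $(S,G)$ whose residual is flat in the region $Y\ge-4L$.

\subsection{Proof of Proposition \ref{approx}}

It remains to fill in the cavity. Let $\Sigma_*=\Sigma|_{y=1}$, a function of $(\tau,q,\omega)$. By admissibility, for $-4L\le Y\le0$ we have
\begin{equation}\label{inner}
\begin{gathered}
\Sigma_*=O(\de^{1+\nu/2}),\qquad\Sigma=\Sigma_*+\de^2\sigma(Y)+O(\de^{2+\nu/2}),\\
\Gamma=\tfrac1\al\log(\kappa\de)+\log B(Y)+O(\de^{\nu/2}).
\end{gathered}
\end{equation}
These remainder bounds are preserved by $\p_s$, by $\de\p_y$ and by derivatives in $(q,\omega)$. Each application of $\ell^{1/r}X_j$ gains at least a factor $\de^{1-\e}$.

For $Y\le-1$, Lemma \ref{layer}(i) gives $I\lesssim|Y|^{-1/2}$. Using $I'=1-2IB'/B$ and the equation for $B$, we get $|I'|\lesssim1$ and $|I''|\lesssim|Y|^{1/2}$. By (\ref{sigma}),
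\begin{equation}\label{sb}
|\sigma^{(j)}|\lesssim|Y|^{2-j}\quad(j\le2),\qquad|\sigma'''|\lesssim|Y|^{1/2},\qquad Y\le-1 .
\end{equation}

Put $A=\chi_+(Y/L+3)\,e^G$, extended by zero into the cavity. For $y\le1$, replace $\Sigma$ by
$$\chi_+(4y-1)\,\Sigma_*+\chi_+(Y/L+5)(\Sigma-\Sigma_*).$$
This leaves $S$ unchanged for $Y\ge-3L$, and $S$ is now smooth up to $R=0$. Finally, we cut off $A$ and $S$ in the region $\ell_0/2\le\ell\le\ell_0$. For $\ell\ge\ell_0/2$ all derivatives are bounded and the required estimates are trivial; we put that region in $\Omega_2$. Assume from now on that $\ell\le\ell_0/2$.

For $Y\le-L$ we have $B\lesssim\exp(-cL^{3/2})$, so $A$ is flat there. For $Y\ge-L$ the residual is flat. This proves (i).

The function $\sigma''$ is bounded on $\R$, and the second derivatives in $y$ of a correction of order $(1+\nu,\nu)$ are $O(\de^{\nu-\e})$. Together with (\ref{tang}), (\ref{inner}), (\ref{sb}) and Proposition \ref{profile}(iii), this proves (ii).

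If $Y\ge-1$, then $A^\al\gtrsim\de\,\ell^{2/r-2}$; we put these points in $\Omega_1$. Let now $Y\le-1$, so that $\ell=\tau$ and $|z|\ge\de$. The computation leading to (\ref{E}) gives
$$\tau^{2-2/r}P=\tfrac\kappa2(1-y^2)+\tau^{2-2/r}A^\al+O(\de^{1+\nu/2}),$$
and the remainder bound is preserved by $\p_s$, $\de\nabla_y$ and $\ell^{1/r}X_j$. The middle term is non-negative and $O(\de)$. Therefore
$$P\asymp\tau^{2/r-2}|z|\asymp\tau^{-2/r}\de^{-2}|Y| .$$
Up to tangential terms, which gain $\de^{2-\e}$, we have $\tau D_t=\p_s+2\nabla_y\Sigma\cdot\nabla_y$, and $|\nabla_y\Sigma|\lesssim|z|$. Also $|D_tA^\al|\lesssim A^\al/\tau+O(\ell^\infty)$ by (i) and (ii). Hence $|D_tP|\lesssim P/\tau$. Finally, (\ref{inner}) and (\ref{sb}) give
$$\tau|\nabla\dv v|\lesssim\tau^{-1/r}\de^{-1}|Y|^{1/2},\qquad|\nabla A|\lesssim\tau^{-1/r}\de^{-1}|Y|^{1/2}A+O(\ell^\infty).$$
So these points can be put in $\Omega_2$, and (iii) is proved. \qed

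\subsection{Proof of Lemma \ref{outer}}\label{S:outer}

The first equation determines $g$ from $\Phi$, and gives $g\in\de^\mu\CC\otimes\OO_{-1}$. It remains to solve
$${\cal W}\Phi:=h_0^{-\nu}\mathop{\rm div}\nolimits_x(h_0^\nu\nabla_x\Phi)-D_0\Big(\frac{D_0\Phi}{\al h_0}\Big)\in\ell^{-1}\de^\mu\CC\otimes\OO_{-1}$$
for a given right-hand side. The point $q$ is a parameter. We decompose the coefficients into spherical harmonics in $\omega$; this is a finite sum and preserves $\CC$. On harmonics of degree $l$,
$${\cal W}(\ell^{-\xi}F(y))=\ell^{-\xi-2/r}W_\xi F,$$
where $W_\xi$ is an ordinary differential operator depending polynomially on $\xi\in\mathbb C$. For $y\le2y_*$, with $\varrho=y^2H^\nu$ and $c^2=\al H$,
$$W_\xi F=\varrho^{-1}(\varrho F')'-\frac{l(l+1)}{y^2}F-\Big(\xi+\frac2r-1+V\p_y\Big)\frac{\xi F+VF'}{c^2}.$$
By Proposition \ref{profile}, the only singular points of $W_\xi$ on $[1,\infty]$ are $1$ and $y_*$.

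It suffices to find, for each $F_0\in\OO_{-1}$, a solution $F_\xi\in\mathbb C+\OO_1$ of $W_\xi F_\xi=F_0$ that is meromorphic in $\xi$. Indeed, the residue at $\xi_1$ of $j!\,(\xi-\xi_1)^{-j-1}\ell^{-\xi}F_\xi$ then solves the equation with right-hand side $\ell^{-\xi_1-2/r}(-\log\ell)^jF_0$. This residue is $\ell^{-\xi_1}$ times a polynomial in $\log\ell$, and we take its real part.

\textbf{Step 1.} Near $z=0$ the equation reads
$$F''+(\nu/z+a_1)F'+z^{-1}a_2F=\tilde F_0\in\OO_{-1},$$
with $a_1,a_2$ analytic in $z$. Put $\tilde\varrho=z^\nu\exp\int_0^za_1$. The Volterra equation
$$F=F|_{z=0}+\int_0^z\tilde\varrho^{-1}\int_0^{z'}\tilde\varrho\,\big(\tilde F_0-a_2F/z''\big)\,dz''dz'$$
has a solution for any $F|_{z=0}$, entire in $\xi$. Iteration shows that $F-F|_{z=0}$ has the expansion required in $\OO_1$. Let $F^{(1)}$ be the homogeneous solution equal to $1$ at $z=0$; it is analytic there.

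At $y_*$, the coefficient of $F''$ has a simple zero. The coefficient of $F'$ is an affine function of $\xi$ with slope $-2V/c^2\ne0$. The Frobenius method gives an analytic solution with any prescribed value at $y_*$, meromorphic in $\xi$. Let $F^{(2)}$ be the homogeneous solution equal to $1$ at $y_*$.

If the Wronskian of $F^{(1)}$ and $F^{(2)}$ is not identically zero in $\xi$, we can match the two families on $(1,y_*)$, with meromorphic coefficients. The solution then continues smoothly to $y=\infty$.

\textbf{Step 2.} Suppose that the Wronskian vanishes identically. Then for some arbitrarily large real $\xi$ there is a non-zero real solution of $W_\xi F=0$, smooth on $[1,y_*]$. Put $k=c^{-2}(\xi F+VF')$ and $E=c^2k^2+F'^2+F^2$. We multiply the equations
$$-W_\xi F=0,\qquad\xi F'+(VF')'=(c^2k)',\qquad\xi F+VF'=c^2k$$
by $\varrho c^2k$, $\varrho F'$ and $\varrho F$, add, and integrate by parts. Since $V=O(z)$, this gives
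$$\xi\int_1^{y_*}\varrho E+\Big[\varrho\big(\tfrac12VE-c^2kF'\big)\Big]_1^{y_*}\le C\int_1^{y_*}\varrho E,$$
where $C$ does not depend on $\xi$. As $k=O(1/z)$, the integrals converge and the boundary term at $1$ vanishes. At $y_*$ we have $V=c$, so the boundary term is $\frac12\varrho c\,((ck-F')^2+F^2)\ge0$. For $\xi>C$ we get $F=0$, a contradiction. \qed

\section{Appendix}

\subsection{The collapsing cavity}

Here we prove Proposition \ref{profile}. In this subsection $x=\log y$, and primes on $w,h,W,Z$ denote $d/dx$. With $d\Psi/dy=-yw/(2r)$ and $H=y^2h/(2r^2)$, the gradient of the first Euler equation and the second one become
\begin{equation}\label{ode}
h'=(1-w)w'-w^2+rw-2h,\qquad w'+3w=\nu\Big((1-w)\frac{h'}h+2(r-w)\Big).
\end{equation}
Since $r\ne2$, the additive constant in $\Psi$ can be chosen so that the first Euler equation itself holds:
\begin{equation}\label{bern}
(1-2/r)\Psi+(y/r)\Psi_y+\Psi_y^2+H=0 .
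\end{equation}
We have $V=y(1-w)/r$ and $\al H-V^2=(y/r)^2\big(h/\nu-(1-w)^2\big)$. The quantity ${\cal K}=h+w^2/2-(3-r)w$ satisfies
\begin{equation}\label{K}
{\cal K}'+2{\cal K}=(r-2)(w'+3w).
\end{equation}
We take $(\nu,r)$ close to $(0,5/2)$, which corresponds to Rayleigh's incompressible solution. We construct two orbits of (\ref{ode}) and match them at $w=1/2$.

\textbf{Step 1. The orbit leaving the cavity.} Put $h=xa$ and $w=1-xb$. For small $x$ and $a>0$, we can solve (\ref{ode}) for $h',w'$ as analytic functions of $(x,a,b,\nu,r)$. Then
$$xa'=h'-a,\qquad xb'=-w'-b .$$
At $x=0$ the right-hand sides vanish for $a=r-1$ and $b=(3-2\nu(r-1))/(1+\nu)$. Their Jacobian in $(a,b)$ has eigenvalues $-1$ and $-1-\nu$. The unstable manifold theorem gives an analytic solution near $x=0$, continuous in $(\nu,r)$. It satisfies the conditions at $y=1$ in (i).

For $\nu=0$ we have $w=e^{-3x}$ and ${\cal K}=(r-\frac52)e^{-2x}$. If also $r=5/2$, then $h=w(1-w)/2$. So, for nearby parameters, the orbit reaches $w=1/2$ transversally, with $h>\nu(1-w)^2$ along the way. At that point
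\begin{equation}\label{K1}
{\cal K}=2^{-2/3}\big(r-\tfrac52\big)+o(1)\quad\text{as }\nu\to0,
\end{equation}
uniformly in $r$.

\textbf{Step 2. The orbit through the sonic point.} Put $w=\nu W$, $h=\nu Z$ and $\vartheta=1-\nu W$. Then (\ref{ode}) becomes
$$Z'=\frac{ZN}{Z-\vartheta^2},\qquad W'=2r-(3+2\nu)W+\vartheta\frac{Z'}Z,$$
where $N=rW-\nu W^2-2Z+\vartheta(2r-(3+2\nu)W)$. For $(\nu,r)=(0,5/2)$ we have
$$N=-2(Z-1)-\tfrac12(W-6).$$
After multiplication by $Z-\vartheta^2$, the vector field has a zero at $(Z,W)=(1,6)$, with characteristic polynomial $\la^2+\frac52\la-\frac{13}2$. This saddle persists for nearby parameters and lies on the curve $Z=\vartheta^2$. Its stable manifold is analytic and transversal to that curve. It defines an analytic solution through the sonic point, which we place at $x=0$. For $(\nu,r)=(0,5/2)$, we have $Z'(0)=\la_-$ and $W'(0)=\la_--13$, where $\la_-$ is the negative root.

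\emph{Case $x>0$.} Let first $(\nu,r)=(0,5/2)$. In the region $0<Z<1$, $W<6$ we have $Z'/Z<-2$, and $W'=-15$ on $W=6$. The orbit stays in this region and $Z\to0$. The equation
$$W'=3-3W-\frac{6-W}{2(1-Z)}$$
then shows that $W\to0$. For all nearby parameters the origin is a sink, near which
$$Z'=Z\big(-2r+O(|W|+Z)\big),\qquad W'=-rW+O(W^2+Z).$$
So the orbit still tends to the origin, with $0<Z<\vartheta^2$ for $x>0$. With $\zeta=e^{-rx}$, the functions $W/\zeta$ and $Z/\zeta^2$ have finite limits at $\zeta=0$, the second one positive. They solve a system in $\zeta$ which is regular at $\zeta=0$. In view of (\ref{bern}), this gives (iii).

\emph{Case $x<0$.} Let first $(\nu,r)=(0,5/2)$. In the region $Z>1$, $W>6$ we have $Z'<0$ and $W'<5-3W$. So the orbit stays in this region as $x$ decreases, and $W\gtrsim e^{-3x}$. Away from $x=0$ we have $|Z'|+|W'|\lesssim Z+W$, so the orbit exists for all $x<0$ and $\log Z=O(1+|x|)$. Put
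$$k=Z+\nu W^2/2-(3-r)W,$$
so that ${\cal K}=\nu k$ and $k'+2k=(r-2)(W'+3W)$. The function $j=k-\frac12\log Z$ satisfies $j'+2j=\frac52-\log Z$. Hence $k=O(e^{-2x})$ and $k/W\to0$ as $x\to-\infty$.

Now let $(\nu,r)$ be close to $(0,5/2)$, with $\nu>0$. In the region
$$W\ge16,\qquad\nu W\le1/2,\qquad Z\ge W/8,$$
we have $|W'+3W|\le C_*$, with an absolute constant $C_*$. By continuity, there is a fixed $x_1<0$ at which $W_1:=W(x_1)\ge200(C_*+1)$ and $|k|\le W_1/50$. For $x\le x_1$, as long as the orbit is in the region, $W'<0$ and
$$W\ge\tfrac12W_1e^{3(x_1-x)},\qquad|k|\le\tfrac1{40}W_1e^{2(x_1-x)}\le W/20 .$$
Then $Z\ge(3-r-\frac14-\frac1{20})W>W/8$. So the orbit stays in the region until it crosses $w=1/2$ transversally. At that point $e^{3(x_1-x)}\lesssim1/\nu$, and therefore
\begin{equation}\label{K2}
{\cal K}=O(\nu^{1/3}),
\end{equation}
uniformly in $r$.

\textbf{Step 3. Matching.} Fix a small interval around $5/2$. The two values of $\cal K$ at $w=1/2$ depend continuously on $r$. By (\ref{K1}) and (\ref{K2}), for small $\nu$ their difference has opposite signs at the ends of the interval. So they agree for some $r$, and the two orbits then meet. As (\ref{ode}) is autonomous, a translation in $x$ joins them into one solution, which satisfies (i)--(iii). \qed

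\subsection{The boundary layer}\label{S:layer}

Here we prove Lemma \ref{layer}. Hastings and McLeod \cite[Theorem 1]{HM} proved, up to a reflection and a rescaling, that for any $\al>0$ the equation $B''=B^{\al+1}-YB$ has a positive solution with $B(-\infty)=0$ and $B\sim Y^{1/\al}$ at $+\infty$.

(i) The equation has a formal solution of the stated form. Let $\hat B$ be a smooth function with that expansion. The difference $k=B-\hat B$ is polynomially bounded at $+\infty$ and solves
$$k''=(\al+o(1))Yk+O(Y^{-\infty}).$$
Comparison with $CY^{-N}+\e e^Y$ gives $k=O(Y^{-\infty})$, and the equation gives the same for the derivatives. On $Y<0$, $B$ is the solution of $B''=(|Y|+B^\al)B$ that decays at $-\infty$. Sturm comparison gives $B'/B\asymp|Y|^{1/2}$ for $Y\le-1$. The Riccati equation $(B'/B)'=B^\al-Y-(B'/B)^2$ shows that all derivatives of $B'/B$ are polynomially bounded.

(iii) At $+\infty$ we have $B^2J\in\II_{-1}$, so its primitive has an expansion of the type in $\II_0$. At $-\infty$, (i) shows that $B^{-2}\int_{-\infty}^YB^2J$ is polynomially bounded. So are its derivatives, by the first order equation it satisfies.

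(ii) At $+\infty$ the term $\al B^\al J_1$ dominates the others by a factor $Y^3$. So there is a formal solution, and after subtracting it we may assume that $J$ is rapidly decreasing at $+\infty$. The function $k=BJ_1$ must solve
$$-k''+\big((\al+1)B^\al-Y\big)k=BJ,$$
and $BJ$ is a Schwartz function. The potential grows linearly at both ends. The quadratic form of the operator equals $\int B^2J_1'^2+\al B^{\al+2}J_1^2$, which is positive. Hence there is a Schwartz solution $k$, and $J_1=k/B$ is rapidly decreasing at $+\infty$. At $-\infty$, the identity
$$B^2J_1'=\int_{-\infty}^Y\big(\al B^{\al+1}k-B^2J\big)$$
shows, as in (iii), that $J_1$ and its derivatives are polynomially bounded. \qed

\end{document}
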